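\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\def\Sym{\operatorname{Sym}}
\def\Gr{\operatorname{Gr}}
\def\gr{\operatorname{gr}}
\def\Hom{\operatorname{Hom}}
\def\Ker{\operatorname{Ker}}
\def\Aut{\operatorname{Aut}}
\def\Proj{\operatorname{Proj}}

\title[Fano manifolds with a dilation]{Characterizations of Fano manifolds of Picard number one with a dilation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{variety of minimal rational tangents, local equivalence, local rigidity, symbol algebra}
\subjclass[2020]{14J45, 32G05, 32M12}

\begin{document}

\begin{abstract}
Let $X$ be a Fano manifold of Picard number one whose variety of minimal rational tangents $Z$ at a general point is smooth, connected and of positive dimension. Suppose that a $\mathbb C^*$-action fixes this point and has weight one on the span of $Z$, and that $b_4(X)=b_2(Z)$. We prove that every Fano manifold of Picard number one with the same variety of minimal rational tangents degenerates to $X$. Thus local rigidity of $X$ implies that $X$ is characterized by $Z$. The condition on Betti numbers cannot be dropped. The proof uses no Cartan connection and no classification. It gives one argument for the theorems of Mok, Hong--Hwang and Hong--Kim, and it also characterizes linear sections of small codimension in the varieties treated there.
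\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a complex projective manifold covered by a family $\mathcal K$ of minimal rational curves. The directions of the members of $\mathcal K$ through a general point $x$ form a projective variety $\mathcal C_x\subset\mathbb PT_xM$, the variety of minimal rational tangents (Definition \ref{d.vmrt}). The program of Hwang and Mok asks how much of a Fano manifold of Picard number one can be read off from $\mathcal C_x$. For several classes of varieties the answer is that all of it can.

\begin{theorem}[\cite{Mk08}, \cite{HH}, \cite{HL21}, \cite{HLG2}, \cite{HK}]\label{t.known}
Let $X$ be a rational homogeneous variety associated to a long simple root, or a smooth nonhomogeneous projective horospherical variety of Picard number one. If a Fano manifold $M$ of Picard number one has, at a general point, the same variety of minimal rational tangents as $X$, then $M\simeq X$.
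\end{theorem}

The proofs have two steps. One shows that the geometric structure defined by the varieties $\mathcal C_x$ is locally equivalent to that of $X$, and one extends the equivalence by the Cartan--Fubini theorem of \cite{HM01}. The second step is general, but the first, as Hong and Kim point out, has been carried out separately for each $X$. Typically one proves that $\mathcal C_x$ does not degenerate along a minimal rational curve, computes a Lie algebra cohomology, and kills each component of a curvature. Hwang's survey \cite{Hw26} likewise presents the local problem as an independent question for each projective variety. The criteria used in \cite{FH18} and \cite{Li} apply when $\mathcal C_x$ spans $T_xM$, and they require a computation of torsion in each case.

In this paper we prove a general theorem behind these results. It rests on the following notion.

\begin{definition}\label{d.dilation}
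Let $X$ be a Fano manifold of Picard number one with a family of minimal rational curves whose variety of minimal rational tangents $Z\subset\mathbb PT_oX$ at a general point $o$ is smooth, connected and of positive dimension. A \emph{dilation} of $X$ is a $\mathbb C^*$-action which fixes $o$ and has weight one on the linear span of $Z$ in $T_oX$.
\end{definition}

Here it is enough that $o$ be regular in the sense of Proposition \ref{p.regular}. When $Z$ spans $T_oX$, dilations are the actions of Euler type studied by Fu and Hwang \cite{FH20}. We say that $M$ \emph{degenerates to} $X$ if there is a flat projective family over $\mathbb C$ whose fiber at $0$ is $X$ and whose other fibers are all isomorphic to $M$. Our main result is the following.

\begin{theorem}\label{t.main}
Let $X$ be a Fano manifold of Picard number one with a dilation, and assume that $b_4(X)=b_2(Z)$. Let $M$ be a Fano manifold of Picard number one with a family of minimal rational curves such that $\mathcal C_x\subset\mathbb PT_xM$ is projectively equivalent to $Z\subset\mathbb PT_oX$ for a general $x\in M$. Then $M$ degenerates to $X$. In particular, if $H^1(X,TX)=0$, then $M$ is biholomorphic to $X$.
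\end{theorem}

Nothing is assumed about the fundamental forms of $Z$, its deformations, or the structure of $\Aut(X)$. Without the hypothesis on $b_4$ the theorem is false: Example \ref{e.sharp} gives two Fano sixfolds of Picard number one, one of them with a dilation, which have the same variety of minimal rational tangents and are not deformation equivalent.

The same argument treats the local equivalence problem, with no condition on the Picard number of $M$. By a neighborhood of an immersed rational curve in $M$ we mean a manifold $W\supset\mathbb P^1$ with a local biholomorphism $W\to M$ extending the immersion.

\begin{theorem}\label{t.local}
Let $X$ be as in Theorem \ref{t.main}. Let $M$ be a projective manifold with a family of minimal rational curves such that $\mathcal C_x\subset\mathbb PT_xM$ is projectively equivalent to $Z\subset\mathbb PT_oX$ for a general $x$. Assume that the spans of the $\mathcal C_x$ generate $TM$ under Lie brackets. Then there are a Fano manifold $M^\natural$ which degenerates to $X$ and a local biholomorphism from a neighborhood of some member of the family to $M^\natural$. If $H^1(X,TX)=0$, then $M^\natural\simeq X$.
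\end{theorem}

The method also works with singular models, and so it applies to manifolds which need not have any vector field. For $X$ with a dilation, put
\[
\gamma(X)=\min\{j\geq1: b_{2j}(X)\neq b_{2j-2}(Z)\},
\]
with $\min\emptyset=\infty$. The hypothesis of Theorem \ref{t.main} says that $\gamma(X)\geq3$.

\begin{theorem}\label{t.sections}
Let $X$ be a Fano manifold of Picard number one with a dilation and with $H^1(X,TX)=0$, and let $H$ be the ample generator of its Picard group. Let $T\subset T_oX$ be a subspace of codimension $c$ with $\mathbb PT$ transversal to $Z$, where $c\leq\gamma(X)-3$ and $c<\dim Z$. Let $M$ be a Fano manifold of Picard number one such that $\mathcal C_x\subset\mathbb PT_xM$ is projectively equivalent to $Z\cap\mathbb PT\subset\mathbb PT$ for a general $x$. Then $M$ is biholomorphic to a complete intersection of $c$ divisors in $|H|$.
\end{theorem}

For instance, this characterizes the smooth linear sections of codimension at most $3$, $5$ and $9$ of the adjoint varieties of $E_6$, $E_7$ and $E_8$. It also characterizes the smooth hyperplane sections of every $G/P$ of Picard number one with $G$ simply laced and $\dim Z\geq2$. Such sections usually have moduli \cite{BFM}, and they are characterized as a class.

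The idea of the proof is to reconstruct the anticanonical ring of $M$. Near $x$, to leading order, $M$ is a graded nilpotent group $N$ and its minimal rational curves are cosets of one-parameter subgroups. The leading term of a section of a line bundle of degree $e$ is a polynomial on $N$ which has degree at most $e$ on each of these cosets. We show that every such polynomial is a leading term. The obstructions lie in the first cohomology of line bundles on an open subset $Y\subset X$, and the condition $b_4(X)=b_2(Z)$ says precisely that $X\setminus Y$ has codimension at least three. The same vanishing shows that $Z$ determines $N$.

Several ingredients come from earlier work. The degeneration is modeled on Pinkham's degeneration of a pointed curve to the monomial curve of its Weierstrass semigroup \cite{Pi}, and it is a weighted version of the passage from a projective variety to the model of its fundamental forms in \cite{FH20}. For weighted jets and linear equations on filtered manifolds, see \cite{DMM}. The use of relative differential forms on the universal family is borrowed from the Penrose transform. Analytic continuation along minimal rational curves is due to Hwang and Mok \cite{HM01}, and Hwang \cite{Hw21} completed Heisenberg groups along their lines.

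We recover Theorem \ref{t.known} in Section \ref{s.examples}, except for the odd symplectic Grassmannians $(C_m,\alpha_{i+1},\alpha_i)$ with $i+1<m$. The natural $\mathbb C^*$-action on these varieties is not a dilation, and we do not treat them or the homogeneous varieties of short root type in general.

This paper is organized as follows. Section \ref{s.vmrt} recalls facts on minimal rational curves and symbol algebras. Section \ref{s.flat} introduces the obstruction and a criterion for its vanishing. In Section \ref{s.sections} we construct sections of line bundles and obtain the degeneration. Theorems \ref{t.main} and \ref{t.local} are proved in Section \ref{s.dilation}, and Theorem \ref{t.sections} in Section \ref{s.linear}.

\section{Varieties of minimal rational tangents}\label{s.vmrt}

\subsection{Definitions and properties}

Sheaves and their cohomology are taken in the analytic topology. We write $\widehat Z$ for the affine cone over a projective variety $Z$, and $\widehat z$ for the line corresponding to $z\in Z$.

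\begin{definition}\label{d.vmrt}
Let $M$ be a projective manifold of dimension $n$. Let $\mathcal K$ be an irreducible component of the normalized space of rational curves on $M$, with universal $\mathbb P^1$-bundle $\rho:\mathcal U\to\mathcal K$ and evaluation map $\mu:\mathcal U\to M$. It is a \emph{family of minimal rational curves} if $\mu^{-1}(x)$ is nonempty and projective for general $x$. The image $\mathcal C_x$ of the tangent map $\mu^{-1}(x)\to\mathbb PT_xM$ is the \emph{variety of minimal rational tangents} at $x$. A member $f:\mathbb P^1\to M$ is \emph{standard} if $f^*TM\simeq\mathcal O(2)\oplus\mathcal O(1)^p\oplus\mathcal O^{n-p-1}$.

We call $\mathcal K$ \emph{regular} if $\mathcal C_x$ is smooth, connected and of dimension $p>0$ for general $x$. Let $D=D^1$ be the distribution spanned by the $\widehat{\mathcal C}_x$, and put $D^{k+1}=D^k+[D,D^k]$. We call $\mathcal K$ \emph{generating} if $D^k=TM$ at a general point for some $k$.
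\end{definition}

For general $x$, the fiber $\mu^{-1}(x)$ is smooth, and the tangent map is a finite morphism \cite{Ke} which is birational onto $\mathcal C_x$ \cite{HM04}. It is immersive exactly at the standard curves \cite[Proposition 2.7]{Ar}. If $\mathcal C_x$ is smooth, the tangent map is therefore an embedding, and we obtain the following.

\begin{proposition}\label{p.regular}
If $\mathcal K$ is regular, there is a nonempty Zariski open set $M'\subset M$ such that
\begin{enumerate}
\item every member of $\mathcal K$ meeting $M'$ is standard;
\item all the $D^k$ are subbundles of $TM$ over $M'$;
\item $\mu$ is proper with connected fibers over $M'$, and the tangent map embeds $\mu^{-1}(M')$ in $\mathbb PD$.
\end{enumerate}
\end{proposition}

We let $M'$ be the largest such set and call its points \emph{regular}. Along the fiber of $\rho$ given by a standard curve $C$, the space $\mathcal U$ is smooth and $\mu$ is a submersion. If $N_C$ is the normal bundle, then $T_{[C]}\mathcal K=H^0(N_C)$, and $\Ker d\mu$ restricts to the kernel of $H^0(N_C)\otimes\mathcal O\to N_C$. Hence the bundle $\Omega^1_\mu$ of relative forms satisfies
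\begin{equation}\label{e.omega}
\Omega^1_\mu|_{\rho^{-1}([C])}\simeq\mathcal O(1)^p.
\end{equation}
Moreover, if $v\neq0$ is tangent to $C$ at a regular point $x$, then $T_v\widehat{\mathcal C}_x$ is the fiber of the subbundle $\mathcal O(2)\oplus\mathcal O(1)^p$. See \cite[Section 1]{HM99} for these facts and for the next one.

\begin{proposition}[Section 1.2 of \cite{HM99}]\label{p.HM}
Let $\mathcal K$ be regular.
\begin{enumerate}
\item If $M$ has Picard number one, then $\mathcal K$ is generating.
\item For $x\in M'$ and $0\neq v\in\widehat{\mathcal C}_x$, the bracket $\wedge^2D_x\to T_xM/D_x$ vanishes on $v\wedge T_v\widehat{\mathcal C}_x$.
\end{enumerate}
\end{proposition}

The second statement is proved there for general $x$ and $v$, and it follows in this form by continuity.

\subsection{Symbol algebras}

Let $\mathfrak m=\bigoplus_{k\geq1}\mathfrak m_k$ be a finite-dimensional graded Lie algebra. We identify its simply connected group $N$ with $\mathfrak m$ by the exponential map. Let $\delta_t$ be the automorphism which acts by $t^k$ on $\mathfrak m_k$. A polynomial $f\in\mathbb C[N]$ has \emph{weight} $k$ if $f\circ\delta_t=t^kf$.

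Suppose that $\mathcal K$ is regular and generating, and let $x\in M'$. The \emph{symbol algebra} at $x$ is $\mathfrak m=\bigoplus_kD^k_x/D^{k-1}_x$, where $D^0=0$. Choose a frame $\xi_1,\dots,\xi_n$ near $x$, with $\xi_i$ a section of $D^{w_i}$, which induces a basis of $\mathfrak m$. The chart $u\mapsto\exp(\sum u_i\xi_i)(x)$ identifies a neighborhood of $x$ with a neighborhood of the identity in $N$. Let $F^k\subset\mathcal O_{M,x}$ be the ideal generated by the monomials in $u$ of weight at least $k$, so that $\gr\mathcal O_{M,x}=\mathbb C[N]$.

\begin{lemma}[cf. \cite{Be}]\label{l.symbol}
A section $\xi$ of $D$ maps $F^k$ to $F^{k-1}$. The induced derivation of $\mathbb C[N]$ is the left-invariant vector field with value $\xi(x)\in\mathfrak m_1$.
\end{lemma}

\begin{proof}
Write $[\xi_i,\xi_j]=\sum c^k_{ij}\xi_k$, so that $c^k_{ij}=0$ for $w_k>w_i+w_j$. The pull-back of the dual coframe $\theta$ by $(r,u)\mapsto ru$ is $u\,dr+\eta$, where
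\[
\partial_r\eta^k=du_k-\sum_{i,j}c^k_{ij}(ru)\,u_i\,\eta^j,\qquad\eta|_{r=0}=0.
\]
The coframe $t^{-w_k}\delta_t^*\theta^k$ satisfies the same linear equations with $t^{w_i+w_j-w_k}c^k_{ij}\circ\delta_t$ in place of $c^k_{ij}$. These functions are holomorphic at $t=0$, where they become the structure constants of $\mathfrak m$. So the rescaled coframe converges to the Maurer--Cartan form of $N$. Dually, $t\,\delta_t^*\xi$ converges to the left-invariant vector field with value $\xi(x)$.
\end{proof}

\section{Flat models}\label{s.flat}

\subsection{Unobstructed pairs}

\begin{definition}
A \emph{pair} $(\mathfrak m,Z)$ consists of a graded Lie algebra $\mathfrak m$ as above and a connected projective submanifold $Z\subset\mathbb P\mathfrak m_1$ such that
\begin{equation}\label{e.isotropic}
[v,T_v\widehat Z]=0\quad\text{for all }0\neq v\in\widehat Z.
\end{equation}
It is \emph{fundamental} if $\widehat Z$ generates $\mathfrak m$. The \emph{lines} of $N\times Z$ are the curves $\{(g\exp v,z):v\in\widehat z\}$ with $g\in N$ and $z\in Z$.
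\end{definition}

By Proposition \ref{p.HM}, the symbol algebra and the variety $\mathcal C_x$ at a regular point form a fundamental pair.

For $j=0,1$ consider the sheaf $\mathcal B^j=\mathbb C[N]\otimes\Omega^j_Z$ on $Z$, graded by weight, and let $d:\mathcal B^0\to\mathcal B^1$ be the differential along $Z$. On a line lying over $z$, a section of $\mathcal B^j$ restricts to a polynomial with values in $\wedge^jT^*_zZ$. For $e\geq0$ put
\begin{align*}
\mathcal A^j_e&=\{b\in\mathcal B^j: b\text{ has degree at most }e+j\text{ on every line}\},\\
R_e&=\{f\in\mathbb C[N]: f\text{ has degree at most }e\text{ on every line}\}.
\end{align*}
These are graded by weight, because $\delta_t$ permutes the lines over each $z$. The sum $R=\bigoplus_{e\geq0}R_e$ is a ring.

\begin{definition}\label{d.unobstructed}
The pair $(\mathfrak m,Z)$ is \emph{unobstructed} if the following holds for all $e,k\geq0$. Whenever $\{O_i\}$ is an open cover of $Z$ and $b_i\in\mathcal B^0(O_i)$ are of weight $k$ with
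\[
b_i-b_j\in\mathcal A^0_e\quad\text{and}\quad db_i\in\mathcal A^1_e,
\]
there is $h\in\mathbb C[N]$ of weight $k$ such that $b_i-h\in\mathcal A^0_e$ for all $i$.
\end{definition}

The case $e=0$ already implies that $Z$ determines $\mathfrak m$. For the varieties of Theorem \ref{t.known} which we consider, this property was checked by representation theory (\cite[Proposition 7]{HM02}, \cite[Section 5]{HK}).

\begin{proposition}\label{p.universal}
If $(\mathfrak m,Z)$ is fundamental and unobstructed, then $\mathfrak m$ is the quotient of the free Lie algebra on $\mathfrak m_1$ by the relations \eqref{e.isotropic}.
\end{proposition}

\begin{proof}
That quotient maps onto $\mathfrak m$. Suppose that the kernel $\mathfrak k$ is nonzero, and let $k\geq2$ be its lowest degree. Dividing by $\mathfrak k_{>k}$ and by a hyperplane of $\mathfrak k_k$, we get a fundamental pair $(\widetilde{\mathfrak m},Z)$, where $\widetilde{\mathfrak m}$ is an extension of $\mathfrak m$ by a central line $\mathfrak c$ of degree $k$. Let $a$ be a linear form of weight $k$ on $\widetilde{\mathfrak m}$ which is nonzero on $\mathfrak c$. We regard it as a function on the group $\widetilde N$.

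Cover $Z$ by open sets $O_i=\{s_i\neq0\}$ with $s_i\in\mathfrak m_1^*$. Let $v_i(z)\in\widehat z$ be the vector with $s_i(v_i(z))=1$. The function
\[
a_i(g,z)=a\bigl(g\exp(-s_i(g)v_i(z))\bigr)
\]
on $\widetilde N\times O_i$ is constant on lines. The difference $b_i=a-a_i$ is invariant under $\exp\mathfrak c$, so it is an element of $\mathcal B^0(O_i)$ of weight $k$. We have $b_i-b_j=a_j-a_i\in\mathcal A^0_0$.

Let $V$ be the vector field on $\widetilde N\times O_i$ given by the left-invariant fields $v_i(z)$, and let $\partial$ be a local vector field on $O_i$. Then $[\partial,V]$ is given by $\partial v_i\in T_{v_i}\widehat Z$, and it commutes with $V$ by \eqref{e.isotropic}. Since $Va_i=0$, we get
\[
V^2\partial a_i=-V[\partial,V]a_i=0.
\]
Thus $db_i=-da_i$ belongs to $\mathcal A^1_0$.

By hypothesis there is $h\in\mathbb C[N]$ such that $b_i-h$, and hence $a-h$, is constant on lines. As $\widehat Z$ generates $\widetilde{\mathfrak m}$, the function $a-h$ is constant on $\widetilde N$. This is impossible, since its derivative along $\mathfrak c$ is nonzero.
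\end{proof}

\subsection{Completions}

The lines are the fibers of a bundle of affine lines $N\times Z\to\mathbf L$, and $\mathbf L\to Z$ has fibers $\mathbf L_z=N/\exp\widehat z$. Adding one point to each line gives a $\mathbb P^1$-bundle $\mathbf U\to\mathbf L$. We identify $\mathbf L$ with its section at infinity.

\begin{definition}
A \emph{completion} of $(\mathfrak m,Z)$ is a smooth algebraic variety $Y$ containing $N$ as a dense open subset, such that
\begin{enumerate}
\item the projection $N\times Z\to N$ extends to a smooth surjective morphism $\mu:\mathbf U\to Y$, and the preimage of $E:=Y\setminus N$ is $\mathbf L$;
\item each fiber of $\mathbf L\to E$ is connected and is contained in some $\mathbf L_z$.
\end{enumerate}
\end{definition}

In this situation $E$ is a smooth divisor and $\mu^*E=\mathbf L$.

\begin{proposition}\label{p.completion}
Let $Y$ be a completion of $(\mathfrak m,Z)$. Suppose that $Y$ is open in a Cohen--Macaulay projective variety $X$, with complement of codimension at least three. Suppose that $\mathcal O_Y(E)$ extends to a line bundle $H$ on $X$ with $H^1(X,eH)=0$ for all $e\geq0$. Then $R_e=H^0(X,eH)$, and $(\mathfrak m,Z)$ is unobstructed.
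\end{proposition}

\begin{proof}
A section of $\mathcal B^0$ lies in $\mathcal A^0_e$ if and only if it has a pole of order at most $e$ along $\mathbf L$. Since $X$ is normal, this gives $R_e=H^0(X,eH)$.

A one-form pulled back from $Z$ vanishes on the fibers of $\mu$ over $E$. So, as a section of $\Omega^1_\mu$, it vanishes along $\mathbf L$. It follows that sections of $\mathcal A^1_e$, viewed as meromorphic sections of $\Omega^1_\mu$, have poles of order at most $e$.

Let $b_i$ be as in Definition \ref{d.unobstructed}. They have degree at most $k$ on lines, so we may assume that $k>e$. They define a global section $\beta$ of $\mathcal O_{\mathbf U}(k\mathbf L)/\mathcal O_{\mathbf U}(e\mathbf L)$, whose differential along the fibers of $\mu$ is zero by the preceding paragraph. Since $\mu$ is a submersion with connected fibers, $\beta$ is the pull-back of a section of $\mathcal O_Y(kE)/\mathcal O_Y(eE)$. Scheja's extension theorem \cite{Sc} applies because $X$ is Cohen--Macaulay and $X\setminus Y$ has codimension at least three. It gives
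\[
H^1(Y,\mathcal O(eE))=H^1(X,eH)=0.
\]
So our section lifts to a section $h$ of $\mathcal O_Y(kE)$. Then $b_i-h$ has degree at most $e$ on every line, and the same is true when $h$ is replaced by its component of weight $k$.
\end{proof}

\section{Sections of line bundles}\label{s.sections}

In this section $M$ is a projective manifold with a regular generating family $\mathcal K$, and $L$ is a line bundle of degree $e\geq0$ on the members of $\mathcal K$. For $j=0,1$ let
\[
\mathcal P^j\subset\Omega^j_\mu\otimes\mu^*L
\]
be the subsheaf, over $\mu^{-1}(M')$, of those germs which extend holomorphically to a neighborhood of the whole fiber of $\rho$. The differential $d_\mu$ along the fibers of $\mu$ is defined near these curves, so $d_\mu\mathcal P^0\subset\mathcal P^1$.

\begin{definition}
A local section $f$ of $L$ on $M'$ is a \emph{solution} if $\mu^*f$ is a section of $\mathcal P^0$. We write $S_x(L)$ for the space of germs of solutions at $x$.
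\end{definition}

Global sections of $L$ are solutions, and a product of solutions is a solution for the tensor product.

\subsection{Leading terms}

Fix $x\in M'$, with pair $(\mathfrak m,Z)$, and trivialize $L$ near $x$. We identify $Z$ with $\mu^{-1}(x)$ and consider germs on $\mathcal U$ at points of $Z$. The ideals $F^k$ generate a filtration of $\Omega^j_\mu\otimes\mu^*L$, also denoted by $F$. Its associated graded sheaf is $\mathcal B^j$. The operator $d_\mu$ preserves $F$ and induces $d$. We give $\mathcal P^j$ the induced filtration.

\begin{lemma}\label{l.leading}
We have $\gr\mathcal P^j=\mathcal A^j_e$ for $j=0,1$.
\end{lemma}

\begin{proof}
Let $z_0\in Z$. Trivialize the bundle $\rho$ near $\rho(z_0)$, and let $s$ be an affine coordinate on its fibers which is finite at $z_0$. As $\rho|_Z$ is an immersion, we can subtract a function on $\mathcal K$ so that $s$ vanishes on $Z$ near $z_0$. Then $s\in F^1$. Put $V=\partial/\partial s$.

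By \eqref{e.omega}, near the fiber through $z_0$ the bundles $\mu^*L$ and $\Omega^1_\mu\otimes\mu^*L$ are pull-backs of $\mathcal O(e)$ and $\mathcal O(e+1)^p$ from $\mathbb P^1$. So they have frames $\epsilon$ and $\epsilon_1,\dots,\epsilon_p$ near $z_0$ for which
\begin{equation}\label{e.kernel}
\mathcal P^0=(\Ker V^{e+1})\,\epsilon,\qquad
\mathcal P^1=\bigoplus_i(\Ker V^{e+2})\,\epsilon_i.
\end{equation}
The leading terms of these frames are frames of $\mathcal O_Z$ and $\Omega^1_Z$, and they are constant on lines. It therefore suffices to show that, for $r\geq0$, $\gr\Ker V^{r+1}$ consists of the sections of $\mathcal B^0$ of degree at most $r$ on lines.

Complete $u$ to coordinates $(u,z)$ on $\mathcal U$. Since the members of $\mathcal K$ are tangent to $D$,
\[
V=\sum_{w_i=1}v_i(u,z)\,\xi_i+\sum_l\varphi_l(u,z)\frac{\partial}{\partial z_l},
\]
where $v(z)=\sum v_i(0,z)\xi_i(x)$ spans $\widehat z$. The second sum preserves $F^k$. By Lemma \ref{l.symbol}, $V$ maps $F^k$ to $F^{k-1}$ and induces on $\mathcal B^0$ the derivative $V_0$ along lines in the direction $v(z)$. This proves $\gr\Ker V^{r+1}\subset\Ker V_0^{r+1}$. It also shows that the leading term $\bar s$ of $s$ satisfies $V_0\bar s=1$.

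For a germ $\psi$, let $\pi\psi$ be the germ independent of $s$ which equals $\psi$ on $s=0$. Then
\[
\pi\psi\equiv\sum_{l=0}^k\frac{(-s)^l}{l!}V^l\psi\pmod{s^{k+1}}
\]
for every $k$. Hence $\pi$ preserves $F$, and it induces the analogous operator for $V_0$ and $\bar s$. Now let $b\in\Ker V_0^{r+1}$ have weight $k$, and lift it to $\psi\in F^k$. The Taylor polynomial $\sum_{l\leq r}s^l\pi(V^l\psi)/l!$ lies in $F^k\cap\Ker V^{r+1}$. Its class in $\gr^k$ is the Taylor polynomial of degree $r$ of $b$ along lines, which is $b$ itself.
\end{proof}

\subsection{Local solutions}

\begin{lemma}\label{l.finite}
The solutions form a local system of finite rank on $M'$. Moreover, let $f$ be a formal section of $L$ at $x$, and suppose that for every $k$ a sufficiently long truncation $f_k$ of $f$ satisfies $\mu^*f_k\in\mathcal P^0+F^k$ at all points of $Z$. Then $f$ converges and belongs to $S_x(L)$.
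\end{lemma}

\begin{proof}
By \eqref{e.kernel}, the condition $\mu^*f\in\mathcal P^0$ is locally the equation
\begin{equation}\label{e.pde}
V^{e+1}(\mu^*f/\epsilon)=0.
\end{equation}
The fibers of $\mu$ are connected. So a section of $L$ on a connected open subset of $M'$ is a solution as soon as \eqref{e.pde} holds near one point of $\mathcal U$.

Restrict \eqref{e.pde} to the slice $z=\mathrm{const}$ through $z_0$. We get a linear equation $Pf=0$ near $x$, whose principal symbol is the $(e+1)$-st power of a section of $D$ with value $v(z_0)$ at $x$. Choose finitely many points $z_0$ which span $D_x$, and let $P_1,\dots,P_q$ be the corresponding operators. The characteristic variety of the $\mathcal D$-module $\mathcal D/\sum\mathcal DP_i$ lies in the annihilator of $D$. Its ideal is closed under the Poisson bracket by the involutivity theorem, so it lies in the annihilator of every $D^k$, that is, in the zero section. Hence this module is a vector bundle with a flat connection near $x$ (see \cite{Ka} for both facts).

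Consequently every formal solution of $P_1,\dots,P_q$ converges, and every germ of a solution of these equations at a point of a small ball around $x$ extends to that ball. With the first paragraph, this proves the assertion on local systems. The formal section in the statement is annihilated by the $P_i$, so it converges. The left side of \eqref{e.pde} then lies in $\bigcap_kF^k=0$.
\end{proof}

\begin{proposition}\label{p.lift}
We have $\gr S_x(L)\subset R_e$, with equality if $(\mathfrak m,Z)$ is unobstructed.
\end{proposition}

\begin{proof}
The inclusion follows from Lemma \ref{l.leading}. Call a polynomial $f$ in $u$ a \emph{$k$-solution} if $\mu^*f\in\mathcal P^0+F^k$ at every point of $Z$. By Lemma \ref{l.leading}, an element of $R_e$ of weight $k_0$ is a $(k_0+1)$-solution. By Lemma \ref{l.finite}, it is enough to show that any $k$-solution $f$ becomes a $(k+1)$-solution after subtracting a polynomial of weight $k$.

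Choose an open cover $\{O_i\}$ of $Z$ and $a_i\in\mathcal P^0(O_i)$ with $\mu^*f-a_i\in F^k$. Let $b_i\in\mathcal B^0(O_i)$ be the class of $\mu^*f-a_i$ in $\gr^k$. Then $b_i-b_j$ is the class of $a_j-a_i\in\mathcal P^0\cap F^k$, so it lies in $\mathcal A^0_e$. Since $d_\mu\mu^*f=0$, the form $db_i$ is the class of $-d_\mu a_i\in\mathcal P^1\cap F^k$, so it lies in $\mathcal A^1_e$. Thus there is $h\in\mathbb C[N]$ of weight $k$ with $b_i-h\in\mathcal A^0_e$. By Lemma \ref{l.leading} again, $b_i-h$ is locally the class of some $a_i'\in\mathcal P^0\cap F^k$. Then $\mu^*(f-h)-a_i-a_i'\in F^{k+1}$, as required.
\end{proof}

\subsection{Extension and degeneration}

\begin{lemma}\label{l.continuation}
Let $\nu:\mathbb P^1\to M$ be a member of $\mathcal K$ with $\nu(0)=x\in M'$. Every $f\in S_x(L)$ extends to a holomorphic section of $L$ on a neighborhood of this curve.
\end{lemma}

\begin{proof}
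By definition $\mu^*f$ extends to a connected neighborhood of the corresponding fiber of $\rho$. The extension is annihilated by $d_\mu$, by the identity theorem. As $\mu$ is a submersion, near each point $t$ of the fiber the extension is the pull-back of a unique germ of a section of $L$ at $\nu(t)$. These germs give the required section.
\end{proof}

\begin{proposition}\label{p.global}
If $M$ has Picard number one, then $S_x(L)=H^0(M,L)$.
\end{proposition}

\begin{proof}
Let $B$ be an irreducible divisor contained in $M\setminus M'$. A general member of $\mathcal K$ meets $M'$ and avoids any given subvariety of codimension two \cite[II.3.7]{Ko}. Since $B$ is ample, this curve meets $B$ at a point $y$ where $M\setminus M'$ is smooth. By Lemma \ref{l.continuation}, a basis of solutions at a point of the curve continues to linearly independent holomorphic sections of $L$ on a small ball $W$ around $y$. They satisfy \eqref{e.pde} near some point of $\mu^{-1}(W\setminus B)$, so they are solutions on $W\setminus B$. Thus the local system of solutions has trivial monodromy around $B$, and all its sections on $W\setminus B$ extend across $B$.

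The manifold $M$ is Fano, hence simply connected. So $\pi_1(M')$ is normally generated by loops around such divisors $B$, and the local system is constant. Therefore each $f\in S_x(L)$ extends to $M'$. It extends across a nonempty open subset of each $B$, so the negative coefficients of its Laurent expansions along $B$ vanish identically. By Hartogs' theorem it extends to $M$.
\end{proof}

\begin{theorem}\label{t.degeneration}
Let $(\mathfrak m,Z)$ be a fundamental unobstructed pair such that $R$ is finitely generated. Suppose that $\mathcal C_x\subset\mathbb PT_xM$ is projectively equivalent to $Z\subset\mathbb P\mathfrak m$ for one regular point $x$. Then the algebra $A=\bigoplus_{m\geq0}S_x(-mK_M)$ is finitely generated, and $\Proj A$ degenerates to $\Proj R$. If $M$ has Picard number one, then $\Proj A=M$.
\end{theorem}

\begin{proof}
By Propositions \ref{p.HM} and \ref{p.universal}, the symbol algebra at $x$ is a quotient of $\mathfrak m$. Both have dimension $\dim M$, so the pair at $x$ is isomorphic to $(\mathfrak m,Z)$. The degree of $-K_M$ on members of $\mathcal K$ is $p+2$. We trivialize all the bundles $-mK_M$ by powers of one local frame. Proposition \ref{p.lift} then gives an isomorphism of rings
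\[
\gr A\simeq\bigoplus_{m\geq0}R_{m(p+2)}.
\]
Consider the Rees algebra $\mathcal R=\bigoplus_{k\in\mathbb Z}t^{-k}F^kA$, where $F^kA=A$ for $k\leq0$. Its part of degree $m$ is a free $\mathbb C[t]$-module of finite rank. We have $\mathcal R/t\mathcal R=\gr A$ and $\mathcal R[t^{-1}]=A[t,t^{-1}]$. Homogeneous lifts of generators of $\gr A$ generate $\mathcal R$ over $\mathbb C[t]$, by the graded Nakayama lemma. So $\Proj\mathcal R\to\mathbb C$ is the required family. The last assertion follows from Proposition \ref{p.global}.
\end{proof}

\section{Fano manifolds with a dilation}\label{s.dilation}

Let $X$ be a Fano manifold of Picard number one and dimension $n$ with a dilation at the regular point $o$. Its family $\mathcal K$ is generating by Proposition \ref{p.HM}. Let $(\mathfrak m,Z)$ be the pair at $o$.

\subsection{The open cell and its boundary}

We recall the decomposition of Bia{\l}ynicki-Birula \cite{BB}. For a fixed point $y$, let $X^+(y)$ and $X^-(y)$ be the sets of points which tend to $y$ as $t\to0$ and as $t\to\infty$. They are equivariantly isomorphic to the positive and negative weight spaces of $T_yX$. For a component $\Phi$ of the fixed locus, let $\nu(\Phi)$ be the number of negative weights along $\Phi$. Then $X$ is the disjoint union of the sets $X^+(\Phi)=\bigcup_{y\in\Phi}X^+(y)$, which have codimension $\nu(\Phi)$. By \cite{Fr},
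\begin{equation}\label{e.betti}
b_j(X)=\sum_\Phi b_{j-2\nu(\Phi)}(\Phi).
\end{equation}

\begin{lemma}\label{l.cell}
There is an equivariant isomorphism $X^+(o)\simeq N$ under which $\mu^{-1}(X^+(o))$ is $N\times Z$ and the fibers of $\rho$ restrict to the lines.
\end{lemma}

\begin{proof}
The action has weight $k$ on $\mathfrak m_k$, because $\mathfrak m_1$ generates $\mathfrak m$. So $X^+(o)$ is an open affine space. It consists of regular points, since these form an invariant neighborhood of $o$. The $D^k$ are equivariant bundles on it, so we can choose the frame $\xi_i$ of Lemma \ref{l.symbol} to consist of eigenvectors for $\mathbb C^*$. The exponential chart is then equivariant, and it extends by the action to a polynomial isomorphism $N\simeq X^+(o)$. The $\xi_i$ with $w_i=1$ are homogeneous, so they are equal to their left-invariant leading terms.

In this frame the varieties of minimal rational tangents are constant along each orbit of $\mathbb C^*$. Passing to the limit, we see that they all equal $Z$. The fibers of $\rho$ are thus locally generated by a vector field $V_0+\sum\varphi_l(u,z)\,\partial/\partial z_l$, with $V_0$ as in the proof of Lemma \ref{l.leading}. By invariance the functions $\varphi_l$ have weight $-1$ in $u$, so they vanish.
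\end{proof}

\begin{proposition}\label{p.boundary}
The union $Y$ of the members of $\mathcal K$ which meet $N$ is a completion of $(\mathfrak m,Z)$, and $X\setminus Y$ has codimension $\gamma(X)$.
\end{proposition}

\begin{proof}
By Lemma \ref{l.cell}, each fiber of $\rho$ meeting $N\times Z$ is the union of a line and one point. So these fibers form an open subset of $\mathcal U$ isomorphic to $\mathbf U$. The map $\mu$ is a submersion on it, and $\mu(\mathbf L)$ is disjoint from $N$.

For $z\in Z$, let $\infty_z\in\mathbf L_z$ be the point at infinity of the line $\exp\widehat z$, and put $y=\mu(\infty_z)$. The weights of $T_{\infty_z}\mathbf U$ are $-1$ along the line, zero along $Z$, and positive along $\mathbf L_z$. The space $T_yX$ is an equivariant quotient of it. Hence $z\mapsto y$ is a submersion of $Z$ onto a component $\Phi_1$ of the fixed locus, and $\nu(\Phi_1)\leq1$. The orbit $\exp(\widehat z\setminus0)$ lies in $X^-(y)$. So $\nu(\Phi_1)=1$, and this orbit is all of $X^-(y)\setminus\{y\}$. Therefore $y$ determines $z$, and $Z\to\Phi_1$ is an isomorphism.

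The map $\mathbf L_z\to X^+(y)$ is an equivariant map between affine spaces with positive weights, and it is submersive at the origin. Its components can be completed to a system of homogeneous coordinates, in which it is a linear projection. So it is surjective with connected fibers. This shows that $Y=N\cup X^+(\Phi_1)$ is a completion.

Finally, for $j\geq1$, formula \eqref{e.betti} gives
\[
b_{2j}(X)-b_{2j-2}(Z)=\sum_{\Phi\neq\{o\},\Phi_1}b_{2j-2\nu(\Phi)}(\Phi).
\]
The least $j$ for which this is nonzero is the least of these numbers $\nu(\Phi)$, which is the codimension of $X\setminus Y$.
\end{proof}

Since $\gamma(X)\geq2$, the closure of $E=Y\setminus N$ is the only divisor in $X\setminus N$. Its class is therefore the ample generator $H$ of the Picard group. It has degree one on members of $\mathcal K$, so $-K_X=(p+2)H$. Kodaira's vanishing theorem gives
\begin{equation}\label{e.kodaira}
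H^j(X,eH)=0\quad\text{for }0<j<n\text{ and all }e\in\mathbb Z.
\end{equation}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{t.main}]
We have $\gamma(X)\geq3$. By Propositions \ref{p.boundary} and \ref{p.completion} and by \eqref{e.kodaira}, the pair $(\mathfrak m,Z)$ is unobstructed and $R=\bigoplus_eH^0(X,eH)$. The family on $M$ is regular, and it is generating by Proposition \ref{p.HM}. By Theorem \ref{t.degeneration}, $M$ degenerates to $X$. The family is flat with smooth fibers, hence smooth. If $H^1(X,TX)=0$, its fibers near $0$ are biholomorphic to $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.local}]
Let $M^\natural=\Proj A$, with $A$ as in Theorem \ref{t.degeneration}. It degenerates to $X$, so it is a Fano manifold. For $m$ large and divisible, $\mathcal O(m)$ is a relatively very ample line bundle on the family. It restricts to $-mK_X$ on $X$, and so it is numerically equivalent to $-mK_{M^\natural}$ on $M^\natural$.

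By Lemma \ref{l.continuation}, the elements of $S_x(-mK_M)$ extend to a connected neighborhood $W$ of a member of the family through $x$. They define a meromorphic map $\phi:W\dashrightarrow M^\natural$. It has rank $n$ at $x$, because $1,u_1,\dots,u_n$ occur as leading terms. Let $B$ be the fixed divisor of this linear system, and let $B'$ be the ramification divisor of $\phi$. A general small deformation $C\subset W$ of the curve avoids the indeterminacy locus and is not contained in $B\cup B'$. Computing the degree of $\phi^*\mathcal O(m)$ on $C$ in two ways, we get
\[
(-mK_W-B)\cdot C=(-mK_W+mB')\cdot C.
\]
So $C$ is disjoint from $B'$, and $\phi$ is a local biholomorphism near $C$.
\end{proof}

\subsection{Examples}\label{s.examples}

\begin{example}\label{e.homogeneous}
Let $X=G/P\neq\mathbb P^1$ be associated to a long simple root $\alpha$. Then $Z$ is the closed orbit of the Levi subgroup in the projectivization of the first graded piece of $T_oX$, and its marked nodes are the neighbors of $\alpha$ in the Dynkin diagram \cite[Proposition 1]{HM02}. The fundamental coweight of $\alpha$ gives a dilation. The minimal coset representatives of length two are the products $s_\beta s_\alpha$ with $\beta$ a neighbor of $\alpha$, so $b_4(X)=b_2(Z)$. Since $H^1(X,TX)=0$ by \cite{Bo}, Theorem \ref{t.main} gives the theorems of Mok and Hong--Hwang.
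\end{example}

\begin{example}
Let $X=(G,\alpha,\beta)\subset\mathbb P(V_\alpha\oplus V_\beta)$ be one of the horospherical varieties of Pasquier \cite{Pa} listed in the table below. Here $V_\alpha$ and $V_\beta$ are fundamental representations of $G$, with closed orbits $X_\alpha$ and $X_\beta$. Grade each representation by the number of times $\alpha$ is subtracted from its highest weight. Let $\mathbb C^*$ act on the parts of degree $j$ with weight $j$ in $V_\alpha$ and with weight $j+1$ in $V_\beta$. The base point $o$ of $X_\alpha$ lies in the open orbit of $\Aut(X)$, and by the description of $Z$ in \cite[Section 4]{HK} this action is a dilation at $o$.

Let $r$ be the codimension of $X_\beta$. Applying \eqref{e.betti} to the action which scales $V_\beta$, we get $b_4(X)=b_4(X_\alpha)+b_{4-2r}(X_\beta)$.
\begin{center}
\begin{tabular}{l|ccl}
$X$ & $b_4(X_\alpha)$ & $r$ & $Z$\\
\hline
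$(B_m,\alpha_{m-1},\alpha_m)$, $m\geq3$ & $2$ & $m$ & a $\mathbb P^{m-1}$-bundle over $\mathbb P^1$\\
$(B_3,\alpha_1,\alpha_3)$ & $1$ & $3$ & a hyperplane section of $\Gr(2,5)$\\
$(C_m,\alpha_m,\alpha_{m-1})$, $m\geq2$ & $1$ & $2$ & a $\mathbb P^1$-bundle over $\mathbb P^{m-1}$\\
$(F_4,\alpha_2,\alpha_3)$ & $2$ & $3$ & a $\mathbb P^2$-bundle over $\mathbb P^2$\\
$(G_2,\alpha_2,\alpha_1)$ & $1$ & $2$ & the Hirzebruch surface $\mathbb F_2$
\end{tabular}
\end{center}
In each case $b_4(X)=b_2(Z)$. By \cite{PP}, $H^1(X,TX)=0$ in the first four cases. In the last case $H^1(X,TX)=\mathbb C$, and the nontrivial small deformations are the Grassmannian of lines on the five-dimensional quadric. Its variety of minimal rational tangents is $\mathbb P^1\times\mathbb P^1$, not $\mathbb F_2$. So Theorem \ref{t.main} characterizes all these varieties, including the three types treated in \cite{HK}.
\end{example}

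\begin{example}\label{e.sharp}
Write $S^j=\Sym^j\mathbb C^2$. On $\mathbb C^7=S^2\oplus(S^3)^*$ consider the pencil of skew forms
\[
\omega_\ell(a+b,a'+b')=b'(\ell a)-b(\ell a'),\qquad\ell\in S^1.
\]
This is the Kronecker normal form of a general pencil. So the variety $X\subset\Gr(3,7)$ of subspaces isotropic for the pencil is smooth of dimension six, with $-K_X=\mathcal O(3)$.

Let $\mathbb C^*$ scale the second summand. The fixed points are the isotropic sums $U_1\oplus U_2$. Those with $\dim U_2=j$ form a component $\Phi_j\simeq\mathbb P^j$, for $0\leq j\leq3$; when $j\leq2$ they are given by $U_1=f\cdot S^{2-j}$ with $0\neq f\in S^j$. The negative weight space is the kernel of a surjection $\Hom(U_2,S^2/U_1)\to(\wedge^2U_2^*)^{\oplus2}$, so $\nu(\Phi_j)=j$. By \eqref{e.betti}, $X$ is connected with $b_2(X)=1$ and $b_4(X)=2$.

The open cell consists of the graphs of the $3\times4$ Hankel matrices, and this vector group acts on $X$. The lines through the origin are given by the matrices of rank one. Hence the action is a dilation and $Z\subset\mathbb P^5$ is a rational normal quintic. The minors of sizes $0,1,2,3$ give $h^0(X,\mathcal O(1))\geq1+6+10+4=21$.

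Now let $M$ be a general linear section of $\Gr(2,7)$ of codimension four. It is a Fano sixfold of Picard number one and index three. Its variety of minimal rational tangents is a smooth curve section of $\mathbb P^1\times\mathbb P^4$, again a rational normal quintic. But $h^0(M,\mathcal O(1))=17$. These dimensions are Euler characteristics, so $M$ is not a deformation of $X$.
\end{example}

\section{Linear sections}\label{s.linear}

We keep the notation of Section \ref{s.dilation} and take $T$ and $c$ as in Theorem \ref{t.sections}. By transversality, $T\cap\mathfrak m_1$ is cut out in $\mathfrak m_1$ by $c$ independent linear forms $\lambda_1,\dots,\lambda_c$. Put
\[
\mathfrak m'=(T\cap\mathfrak m_1)\oplus\bigoplus_{k\geq2}\mathfrak m_k,\qquad Z'=Z\cap\mathbb PT.
\]
The manifold $Z'$ is connected because $c<p$. So $(\mathfrak m',Z')$ is a pair, and we mark the objects attached to it with a prime. The $\lambda_i$ belong to $R_1=H^0(X,H)$. Let $X_T\subset X$ be their zero scheme, which may be singular.

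\begin{proposition}\label{p.section}
The scheme $X_T$ is an integral complete intersection of codimension $c$ in $X$. The pair $(\mathfrak m',Z')$ is fundamental and unobstructed, and $R'_e=H^0(X_T,eH)$.
\end{proposition}

\begin{proof}
Put $Y'=X_T\cap Y$. Its intersection with $N$ is $N'$. The pull-back of the section $\lambda_i$ to $\mathbf L$ is the leading coefficient of $\lambda_i$ along lines, that is, the pull-back of $\lambda_i\in H^0(Z,\mathcal O(1))$. So the scheme $E'=X_T\cap E$ is the preimage of $Z'$ under the bundle $E\to Z$. Hence $Y'$ is smooth of codimension $c$, it is transversal to $E$, and $N'$ is dense in it.

Let $z\in Z'$ and $0\neq v\in\widehat z$, and let $C$ be the closure of $\exp\widehat z$. The kernel of the differential of $\mathbf L\to E$ at $\infty_z$ consists of the sections of $N_C$ vanishing at infinity. Their values at $o$ fill $T_v\widehat Z/\widehat z$. Thus the kernel is the subspace $T_v\widehat Z/\widehat z$ of $T_{\infty_z}\mathbf L_z=\mathfrak m/\widehat z$. Transversality gives $T_v\widehat Z+\mathfrak m'=\mathfrak m$. So the map from $\mathbf L'_z$ to the fiber of $E$ over $z$ is submersive at the origin. As in the proof of Proposition \ref{p.boundary}, it is a linear projection in homogeneous coordinates. Since the lines are transversal to $E$, it follows that $Y'$ is a completion of $(\mathfrak m',Z')$.

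The set $X_T\setminus Y'$ lies in $X\setminus Y$, so it has dimension at most $n-\gamma(X)\leq n-c-3$. Hence $X_T$ is a complete intersection, it is Cohen--Macaulay and integral, and the complement of $Y'$ in it has codimension at least three. As $c+1\leq p<n$, the Koszul complex and \eqref{e.kodaira} give $H^1(X_T,eH)=0$ for all $e$. So Proposition \ref{p.completion} applies.

In particular $R'_0=\mathbb C$. If $\widehat{Z'}$ did not generate the nilpotent Lie algebra $\mathfrak m'$, it would lie in the kernel of a nonzero character of $\mathfrak m'$. That character would be a nonconstant element of $R'_0$. Therefore the pair is fundamental.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.sections}]
By Proposition \ref{p.section} and Theorem \ref{t.degeneration}, there is a flat projective family $\mathcal X\to\mathbb C$ with central fiber $X_T$ and all other fibers isomorphic to $M$.

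For $1\leq j\leq c$ we have $TX(-jH)\simeq\Omega_X^{n-1}((p+2-j)H)$. So $H^{1+j}(X,TX(-jH))=0$ by the Akizuki--Nakano theorem. The same vanishing holds for $j=0$ by hypothesis, and the Koszul complex gives $H^1(X_T,TX|_{X_T})=0$. Since $X$ is smooth, this group contains the obstructions to extending the inclusion $X_T\to X$ along the family. Hence over a small disc $\Delta$ the family $\mathcal X$ embeds in $X\times\Delta$.

By \eqref{e.kodaira}, the map $H^0(X,H)\to H^0(X_T,H)$ is surjective and $H^1(X_T,H)=0$. So, after shrinking $\Delta$, the $\lambda_i$ extend to sections of $H$ on $X\times\Delta$ which vanish on $\mathcal X$. By flatness and Nakayama's lemma they generate the ideal of $\mathcal X$ near the central fiber. Thus $M$ is a complete intersection of $c$ divisors in $|H|$.
\end{proof}

\begin{example}
Let $X=G/P$ be as in Example \ref{e.homogeneous}, and let $X_1$ be a smooth linear section of codimension $c<p$. The lines on $X_1$ through a general point are free, so they form a transversal linear section of $Z$ of codimension $c$. If $c\leq\gamma(X)-3$, then by Theorem \ref{t.sections} every Fano manifold of Picard number one with the same variety of minimal rational tangents as $X_1$ is a linear section of $X$ of codimension $c$.

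If $G$ is simply laced, a minimal coset representative of length three involves $s_\alpha$ only once. So $b_6(X)=b_4(Z)$ and $\gamma(X)\geq4$. The varieties of minimal rational tangents of the adjoint varieties of $E_6$, $E_7$ and $E_8$ are $\Gr(3,6)$, the spinor variety of dimension $15$, and $E_7/P_7$. Comparing Poincar\'e polynomials gives $\gamma(X)=6$, $8$ and $12$, respectively.
\end{example}

\end{document}
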